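\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Av}{\operatorname{Av}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\begin{document}
\title{The Average Analytic Rank of Elliptic Curves\\ without the Riemann Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the average analytic rank of all elliptic curves over $\Q$,
ordered by height, is at most $1.76$. Nothing is assumed about zeros of
$L$-functions. The bounds $2$ of Heath-Brown \cite{HB} and $25/14$ of Young
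\cite{Y} required the Riemann Hypothesis, and under that hypothesis we obtain
$1.144$. The proofs combine recent theorems on Selmer groups with a new
mean-value estimate for partial sums of the reciprocal of the $L$-function.
\end{abstract}

\section{Introduction}
This paper bounds the average of the analytic rank $r(E)$ of elliptic curves
over $\Q$. We write $E_{a,b}$ for the curve $y^2=x^3+ax+b$, put
$\Delta=4a^3+27b^2$, and let $\Av$ denote the average over
\[\cC(T)=\{E_{a,b}:\ \max(4|a|^3,27b^2)\le T,\ \Delta\ne0,\
p^4|a\Rightarrow p^6\nmid b\}.\]
Our main result is as follows.
\begin{theorem}
For all sufficiently large $T$ we have $\Av r(E)\le1.76$.
\end{theorem}
Assuming the Riemann Hypothesis for the $L$-functions $L_E(s)$, and with minor
differences in the weighting, Brumer \cite{Bru} obtained the bound $2.3$,
Heath-Brown \cite{HB} obtained $2$, and Baier and Zhao \cite{BZ} obtained
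$27/14$. Young \cite{Y} reached $25/14=1.785\ldots$ under the Generalized
Riemann Hypothesis. If we retain Heath-Brown's assumption we can go
considerably further.
\begin{theorem}
If every $L_E(s)$ satisfies the Riemann Hypothesis, then $\Av r(E)\le1.144$ for
all sufficiently large $T$.
\end{theorem}
The conjectured average is $1/2$. This has been announced for families of
quadratic twists \cite{OA2}, but we are unable to prove it for $\cC(T)$.

Both theorems use three algebraic results. Let
$s(E)=\dim{\rm Sel}_5(E)-\dim E(\Q)[5]$.
\begin{itemize}
\item[(A)] The average of $\#{\rm Sel}_5(E)$ tends to $6$, and the root number is
equidistributed in a family of density exceeding $0.55$ (Bhargava and Shankar
\cite[Theorems 1 and 6]{BS}).
\item[(B)] We have $s(E)\equiv r(E)\pmod 2$ (Dokchitser and Dokchitser \cite{DD}).
\item[(C)] If ${\rm Sel}_{5^\infty}(E)$ has corank $0$ or $1$, then $r(E)$ equals
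this corank. In particular $r(E)=s(E)$ whenever $s(E)\le1$. This is the case
$p=5$ of Theorem 1.1 in the recent preprint \cite{OA1}; see also \cite{BT}.
\end{itemize}
These results leave up to $16.25\%$ of curves for which they give no upper
bound on $r(E)$. Our main task is therefore to prove the next theorem, which
does not use (A), (B) or (C). Let $\pi_j$ be the upper density of the curves
with $r(E)>j$ and $r(E)\equiv j\pmod2$.
\begin{theorem}
We have $\Av r(E)^{9/8}\ll1$. Moreover $\pi_8\le0.062$, $\pi_{10}\le0.017$, and
\[\pi_j\le1.002\left\{\frac1{16j(j-1)}+\frac1{e^{j/2}-1}+\frac{14}{2^j}\right\}
\qquad(j\ge12).\]
\end{theorem}

We shall mollify high derivatives of the completed $L$-function, as Kowalski,
Michel and VanderKam \cite{KMV} did for modular forms. This requires sums of
length $T^{1/2}$, whereas for arbitrary coefficients we can handle a mean square
only up to length $T^{3/8}$. However the coefficients of $1/L_E$ are essentially
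the terms of a singular series, and for these one can apply Poisson summation
to the modulus. (Young \cite{Y} considered a related sum over integer moduli.)
This just reaches $T^{1/2}$. We then pass from $1/L_E$ to $L_E$ by applying the
hyperbola method to $L_E\cdot L_E\cdot L_E^{-1}$, in the spirit of the identities
of Vaughan and Heath-Brown.

\section{Preliminaries}
We put $\cL=\log T$ and $e_n(x)=e(x/n)=\exp(2\pi ix/n)$. Let
\[\E F=T^{-5/6}\sum_{a,b}\omega(aT^{-1/3},bT^{-1/2})F(a,b),\]
where $\omega\ge0$ is a Schwartz function of integral $1$ whose Fourier transform
has compact support. Since $\zeta(10)<1.001$, we may choose $\omega$ so that
\begin{equation}\label{av}
\Av F\le1.002\,\E F\qquad(F\ge0,\ T\mbox{ large}).
\end{equation}

Write $f(x)=x^3+ax+b$, and for $(n,6)=1$ define the multiplicative function
\[\gamma(n)=n^{-2}\sum_{\substack{k\bmod n\\(k,n)=1}}\ \sum_{x,y\bmod n}
e_n(k(y^2-f(x))).\]
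For a given prime $p\ge5$ we put $\gamma_i=\gamma(p^i)$. Then
$\gamma_i=\delta_i-\delta_{i-1}$, where $p^i\delta_i$ is the number of solutions
of $y^2\equiv f(x)\pmod{p^i}$. In particular $\gamma_1=-a_p/p$, where
$a_p=-\sum_x(f(x)/p)$.
\begin{lemma}
If $i\ge2$ and $\gamma_i\ne0$ then $p^{[i/2]}|\Delta$. If $p|\Delta$ there are two
possibilities. Either $\gamma_2=-1/p$, $\gamma_i=0$ for $i\ge3$, and
$p^3\nmid\Delta$; or $\gamma_2=1-1/p$ and $p^2|\Delta$. Finally, if $t\le\infty$ is
maximal with $p^{4t}|a$ and $p^{6t}|b$, then
\[0\le\delta_n\le6(n+1)p^{\min(t,[n/6])}.\]
\end{lemma}
We call $p$ \emph{singular} if $\gamma_2=1-1/p$.

In the sum for $\gamma_i$ only points with $y\equiv f'(x)\equiv0\pmod{p^{[i/2]}}$
contribute, and the sum over $k$ then forces $p^{i-1}|y^2-f(x)$. This gives the
first claim. The second follows from Hensel's lemma, since the unique singular
point modulo $p$ has either $0$ or $p^2$ lifts modulo $p^2$. For the last claim we
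count the values of $y$, obtaining
\[\delta_n\le2\sum_{0\le i\le n/2}p^i\,{\rm meas}\{x\in\mathbb Z_p:p^{2i}|f(x)\}.\]
For such an $x$ the nearest root $\theta$ of $f$ has $v_p(x-\theta)\ge2i/3$. Some
two roots differ by an element of valuation less than $2t+2$, so that
$v_p(x-\theta)>i-t-1$ as well. Hence the measure is at most
$3p^{\min(t,[i/3])-i}$, and the lemma follows.

Put $w=\exp\{(\log\cL)^6\}$. We call $(a,b)$ \emph{regular} if it has height at
most $T^{11/10}$, if $\Delta\ne0$, and if
\begin{equation}\label{sym}
\sum_{p\le x}(a_p^2/p-1)\log p\ll x\exp\{-(\log\cL)^2\}\qquad(w\le x\le T^2).
\end{equation}
\begin{lemma}
All but $O(T^{1/5})$ pairs of height at most $T^{11/10}$ are regular. Moreover
there is a constant $c>0$ such that, for $1\le Y\le T$, the proportion of
$\cC(T)$ with $|\Delta|\le T/Y$, or with $d^2|\Delta$ for some $d>Y$, is $O(Y^{-c})$.
\end{lemma}
Kowalski and Michel \cite[Theorem 2]{KM} consider families of $T^{O(1)}$ cuspidal
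representations of ${\rm GL}_n$, of conductor $T^{O(1)}$, which have the same
component at infinity and satisfy the Ramanujan bound. They show that the total
number of zeros with $\Re s\ge\sigma\ge3/4$ and $|\Im s|\le H$ is
$\ll H^{O(1)}T^{O(1-\sigma)}$. We take $\sigma=1-(\log\cL)^{-3}$ and
$H=\exp\{2(\log\cL)^2\}$, and apply this to the symmetric squares of the curves
without complex multiplication. For the other curves the symmetric square is the
product of the $L$-function of a cusp form of weight $3$, to which the theorem
applies, and one of nine Dirichlet $L$-functions, which have no zeros in this
region. Thus only $T^{o(1)}$ symmetric squares have such a zero, and for the rest
(\ref{sym}) follows from the truncated explicit formula. The symmetric square
determines the curve up to isogeny and quadratic twist \cite[Theorem 4.1.2]{R}, so
each arises from $O(T^{11/60})$ pairs. The same bound holds for the number of
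pairs with $\Delta=0$.

For the second assertion, each $a$ gives $O((T/Y)^{1/2})$ values of $b$ with
$|\Delta|\le T/Y$. Separating the values of $v_p(a)$, one finds that
$p^n|\Delta$ has density $O(p^{-5n/6})$. This deals with $d\le T^{1/6}$, and so
with any $d$ whose prime factors are at most $T^{1/12}$. Suppose then that
$p^2|\Delta$ with $p>T^{1/12}$. If $p|a$ then $p|b$, and there are $O(T^{3/4})$
such pairs. If $p\nmid a$ and $p\le T^{9/20}$ there are $O(1+T^{1/2}p^{-2})$ values
of $b$ for each $a$ and $p$. For larger $p$ we have $4a^3=lp^2-27b^2$ with
$0<|l|\ll T^{1/10}$, and this has $O(T^\ep)$ solutions for each $a$ and $l$. The
lemma follows.

Let $\cG$ be the set of regular $E\in\cC(T)$ with conductor
$N_E\ge T\exp(-\cL^{1/4})$. By Lemma 2 its complement has density
$O(\exp(-c'\cL^{1/4}))$. Since $r(E)\ll\cL$ (see \cite[Proposition 5.7]{IK}), the
complement is negligible in all three theorems.

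\section{Averages of $\gamma(n)$---Initial Transformations}
Let $72|q$ with $q\le T^{1/10}$, and let $\Phi(a,b)$ have period $q$ and modulus at
most $1$. Our two basic estimates, in which $P\le T^{10}$, are as follows.
\begin{lemma}
Let $P\ge1$, $|c_n|\le1$ and $\Pi=PT^{-3/4}$. Then
\[\sum_{\substack{P<n\le2P\\(n,q)=1}}c_n\E[\Phi\gamma(n)]\ll
q^{O(1)}T^\ep(\Pi+\Pi^2+T^{-1/48}).\]
\end{lemma}
\begin{lemma}
Let $w_0$ be smooth and supported in $[\frac14,4]^2$, and let $P=rN_1N_2$ with $r$
a positive integer. Then
\begin{multline*}
\sum_{n_1,n_2}w_0\Big(\frac{n_1}{N_1},\frac{n_2}{N_2}\Big)\E[\Phi\gamma(rn_1n_2)]\\
\ll\frac{(q\tau(r))^{O(1)}}r\Big(1+\frac{rP}T\Big)^{4/3}
\Big\{\cL^9\Big(\frac PT\Big)^{1/6}+T^{-1/13}\Big\},
\end{multline*}
where the sum is restricted to $rn_1n_2>1$ and $(rn_1n_2,q)=1$. The implied constant
is linear in a bound for a fixed number of derivatives of $w_0$.
\end{lemma}
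We prove these together, writing $n=rn_1\cdots n_d$ and $N=N_1\cdots N_d$. For Lemma 4
we have $d=2$. For Lemma 3 we take $d=r=1$ and $N_1=P$, and for the moment replace
$c_n$ by a smooth weight which equals $1$ on $[P,2P]$. Until the end of \S5 implied
constants may contain a bounded power of $q\tau(r)$.

We may suppose that $\Phi$ is the characteristic function of a class $(a_0,b_0)$.
We evaluate the Gauss sum over $y$ in $\gamma(n)$, substitute $h=kx$, and apply
Poisson summation to $a$ and $b$. With $\epsilon_n=1$ or $i$ according as
$n\equiv1$ or $3\pmod4$, this gives
\[\E[\Phi\gamma(n)]=\frac{\epsilon_n}{q^2n^{3/2}}\sum_{h,k}
\hat\omega\Big(\frac{hT^{1/3}}{qn},\frac{kT^{1/2}}{qn}\Big)\Big(\frac{kq}n\Big)
e_n(-h^3\overline{qk^2})e_q((ha_0+kb_0)\bar n).\]
Omitting $n=1$ is the same as omitting $k=0$. Thus $0<|k|\ll K$, where
$K=PT^{-1/2}$, and we may assume that $(r,qk)=1$. We put $c=qk^2$ and, as in
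\cite{HB}, use the relation
\[e_n(-h^3\bar c)=e_c(h^3\bar n)e(-h^3/cn).\]
We split $h$ and the $n_i$ into classes modulo $q$. By quadratic reciprocity the
other arithmetic factors then reduce to a constant of modulus $1$ times $\psi$,
where $\psi$ is the characteristic function of these classes multiplied by
$\prod(n/p)^e$, the product being over $p^e\|k$ with $p|k$ and $p\nmid q$.

Let $H_0=(cP)^{1/3}$. We decompose the range of $h$ smoothly into pieces of size
$H=H_0Z^{1/3}$, where $Z=1,8,64,\ldots$ and $k^2Z\ll K^2$. The piece with $Z=1$ covers
$|h|\ll H_0$, and on the others $|h|\asymp H$. Poisson summation modulo $c$ in $h$
and the $n_i$ transforms the sum for given $k$ and $Z$ into
\begin{equation}\label{dual}
P^{-3/2}HN\sum_{m,\mathbf l}I(\mu,\boldsymbol\nu)\prod_{p|c}F_p(m,\mathbf l),
\qquad\mu=\frac mM,\quad M=\frac{cZ}H,\quad\nu_i=\frac{l_iN_i}{cZ}.
\end{equation}
Here $\prod F_p$ is the mean value of $\psi\,e_c(h^3\bar n+mh+\mathbf l\cdot\mathbf n)$,
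factored by the Chinese Remainder Theorem, and
\[I(\mu,\boldsymbol\nu)=\int w_1(x,\mathbf y)\,
e\Big(-Z\Big\{\frac{x^3}{y_1\cdots y_d}+\mu x+\boldsymbol\nu\cdot\mathbf y\Big\}\Big)
dx\,d\mathbf y\]
for a weight $w_1$ with bounded derivatives. When $d=2$ we put
\[D=rm^3+27l_1l_2,\qquad D_0=rM^3=(cZ)^2/N,\]
so that $\mu^3+27\nu_1\nu_2=D/D_0$. We claim that for any fixed $A$ we have
\begin{equation}\label{arch}
I\ll Z^{-1}(1+|\mu|+|\boldsymbol\nu|)^{-A},
\end{equation}
with a further factor $Z^{-A}$ if $m=0$, and a further factor $(1+Z|D|/D_0)^{-A}$
if $d=2$.

This follows on integrating by parts, unless $Z>1$ and $|\mu|,|\nu_i|\asymp1$. In
that case, for $d=1$, we use stationary phase, since $x^3/y$ has non-zero Hessian.
For $d=2$ we put $y_i=xz_i$. The phase is then $-Zx$ times a function of $\mathbf z$
with a single critical point, which is non-degenerate and has critical value
$\phi=\mu+3(\nu_1\nu_2)^{1/3}$. The integral over $\mathbf z$ is therefore
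$Z^{-1}e(-Zx\phi)$ times a function of $x$ with bounded derivatives. We integrate by
parts in $x$ and note that $D/D_0\ll|\phi|$.

\section{Lemmas 3 and 4---The Complete Sums}
Let $e=v_p(k)$, $\kappa=v_p(q)$ and $f=2e+\kappa$. If $x$ is $m$ or $D$, we say that
$F_p$ has \emph{$x$-mean} at most $B$ if
\[|F_p|\le\sum_{\nu\ge0}A_\nu1(p^\nu|x),\qquad A_\nu\ge0,\qquad\sum A_\nu p^{-\nu}\le B.\]
With a large constant $C$ we put $C_p=(e+1)^2p^{C\kappa}$ for $p|q$. For $p\nmid q$
we put $C_p=2$, $Cp^{1/2}$ or $Ce^2p$, according as $e=1$, $e=2$ or $e\ge3$. Then
$C(k)=\prod_{p|c}C_p$ satisfies
\begin{equation}\label{Ck}
\sum_{0<|k|\le K_1}C(k)\ll K_1\cL^2,\qquad\sum_{0<|k|\le K_1}C(k)^2\ll K_1T^\ep.
\end{equation}
\begin{lemma}
(i) The $m$-mean of $F_p$ is at most $C_pp^{-f}$. When $d=2$ this remains true with
the weight $\tau(p^{3\nu})$ inserted in $\sum A_\nu p^{-\nu}$.

(ii) When $d=2$ the $D$-mean of $F_p$ is at most $C_pp^{-2f}$.

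(iii) If $m=0$ then $F_p$ vanishes unless $v_p(l_i)\ge f-\max(1,2\kappa)$ for each $i$,
and $F_p\ll p^{-2e/3+O(\kappa)}$. If moreover $p\nmid q$, then $|F_p|\le p^{-1-d/2}$
for $e=1$, and $F_p\ll p^{-3/2}$ for $e=2$.
\end{lemma}
We view $F_p$ as an integral over $h\in\mathbb Z_p$ and $y_j\in\mathbb Z_p^\times$,
and split it according to $i=v_p(h)$. Put $\lambda=f-3i$ and $\lambda'=[\lambda/2]$.

Suppose first that $\lambda\ge2\max(1,\kappa)$. We write $h=p^ix$, $m=p^{2i}m'$ and
$l_j=p^{3i}l'_j$. Up to a unit factor the phase is $p^{-\lambda}\phi$, where
\[\phi=\frac{x^3}{ry_1\cdots y_d}+m'x+\mathbf l'\cdot\mathbf y.\]
On translating by multiples of $p^{\lambda-\lambda'}$ we see that only points with
$\nabla\phi\equiv0\pmod{p^{\lambda'}}$ contribute. The $l'_j$ must then be units, and
$v_p(m')=v_p(3)$, so that $m\ne0$. For $d=1$ the conditions are
$3x^2\equiv-m'ry$ and $x^3\equiv l'ry^2$, which have at most $3$ solutions. For $d=2$
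we put $y_j=xz_j$ and $t=1/(rz_1z_2)$, so that $\phi=x\phi_0(\mathbf z)$. The
conditions become $3t\equiv-m'$ and $l'_jz_j\equiv t$. They do not involve $x$, and
have at most $(3,p)$ solutions $\mathbf z$. In either case the piece has modulus at
most $(3,p)p^{-i-2\lambda'}1(p^{2i}|m)$.

When $d=2$ we write $l'_jz_j=t+\eta_j$, and find that
\[\frac D{rp^{6i}}=(\phi_0-3t-\eta_1-\eta_2)^3+27t(t+\eta_1)(t+\eta_2).\]
The terms linear in $\eta_j$ cancel modulo $\phi_0$, so this lies in the ideal
$(\phi_0,p^{2\lambda'})$. If $p|q$ the integral over $x$ vanishes unless
$p^{\lambda-\kappa}|\phi_0$. If $p\nmid q$ then $\psi$ is independent of $x$, and the
integral is a Ramanujan sum. The piece is then at most
\[p^{-i-2\lambda'}\{1(p^{6i+2\lambda'}|D)+p^{-1}1(p^{6i+\lambda-1}|D)\}.\]
Hence for $p\nmid q$ the two means are at most $p^{-f}$ and $2p^{-2f}$ if $i=0$, and at
most $p$ times these if $i\ge1$. The latter case requires $e\ge3$. For $p|q$ we lose
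a factor $p^{O(\kappa)}$.

Suppose next that $p\nmid q$ and $\lambda=1$, so that $e\equiv2\pmod3$ and $i\ge1$. By
periodicity the piece vanishes unless $p^{2i}|m$ and $p^{3i}|l_j$. The matrix
$e_p(ux^3\bar y_1)$ has norm at most $\sqrt{3p}$ for any unit $u$, so the piece is
$O(p^{-i-1/2})$. The means are $O(p^{1/2-f})$ and $O(p^{1/2-2f})$.

The remaining $h$ form a set $p^{i_0}\mathbb Z_p$. If $p\nmid q$ then
$i_0=\lceil f/3\rceil$, and the integral is $p^{-i_0}1(p^{f-i_0}|m)$ times $d$
normalized Gauss or Ramanujan sums modulo $p$. These vanish unless $p^{f-1}|l_j$, and
are at most $p^{-1/2}$ for odd $e$. In particular $p^{2f-2}|D$. If $p|q$ then
$i_0=f/3+O(\kappa)$, and the integral is at most $p^{-i_0}$. By periodicity it vanishes
unless $v_p(m)\ge f-i_0-2\kappa$ and $v_p(l_j)\ge f-2\kappa$.

The lemma follows on adding the $O(e+1)$ pieces. When $p\nmid q$, $e=1$ and $d=2$ we
observe that the two pieces are supported on $p\nmid m$ and $p|m$ respectively. Thus
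$|F_p|\le p^{-2}$, and also $|F_p|\le p^{-2}1(p^2|D)+p^{-3}1(p|D)$.

\section{Lemmas 3 and 4---Completion of the Proofs}
For Lemma 3 we fix $Z$ and a range $|k|\asymp K_1$. The sum to be estimated is
$\Sigma=\sum_nc_n\sum_k\phi_k(n)$, where $\phi_k(n)$ is the smoothly weighted sum over
$h$. By Cauchy's inequality and Parseval's identity,
\[|\Sigma|^2\ll P\int_0^1\Big|\sum_k\hat\phi_k(\theta)\Big|^2d\theta,\qquad
\hat\phi_k(\theta)=\sum_n\phi_k(n)e(n\theta).\]
Now $\hat\phi_k(\theta)$ is given by (\ref{dual}), with $l-c\theta$ in place of $l$ in
$\nu$. Put
\[B_c(\theta)=\sum_l(1+PZ^{-1}|\theta-l/c|)^{-2}.\]
On counting pairs of nearby fractions we have
\[\int_0^1B_{c_1}B_{c_2}\ll ZP^{-1}\{(c_1,c_2)+c_1c_2ZP^{-1}\}.\]
By (\ref{arch}) and Lemma 5(i), the terms $m\ne0$ in $\hat\phi_k$ are
$O(P^{-1/2}C(k)B_c)$. Since $\sum_{k_2}(k_1,k_2)^2\ll K_1^2T^\ep$, it follows from
(\ref{Ck}) that they contribute
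\[\ll T^\ep\{ZK_1^3/P+(ZK_1^3/P)^2\}\ll T^\ep(\Pi^2+\Pi^4)\]
to $|\Sigma|^2$.

By Lemma 5(iii) the terms $m=0$ are $O(P^{-1/2}H_0Z^{-A}|k|^{-1/4}b(k)B_{c^*})$, where
$c^*=q^2\prod_{p|k}p$, and $b$ is multiplicative with $\sum_{e\ge1}b(p^e)\ll1/p$. An
Euler product shows that $\sum b(k_1)b(k_2)(c_1^*,c_2^*)\ll T^\ep$. These terms
therefore contribute
\[\ll T^\ep P^{-1/3}K^{5/6}(1+K^2/P)\ll T^{\ep-1/24}\Pi^{1/2}(1+\Pi),\]
and Lemma 3 follows.

For Lemma 4 we need the bound
\begin{equation}\label{div}
\sum_{\substack{|m|\le M'\\rm^3\ne D}}\tau(|rm^3-D|)\ll r^{1/3}M'\log^7(2rM')
\qquad(M'\ge1,\ 0<|D|\le rM'^3).
\end{equation}
To prove it we use $\tau(n)\ll\sum_{u|n,\,u\le n^{1/3}}\tau(u)$, which is a case of
\cite[Theorem 3]{Bra}. The sum is then $\ll r^{1/3}M'\sum\tau(u)\rho(u)/u$, where
$u\ll r^{1/3}M'$ and $\rho(u)$ counts the roots of $rm^3\equiv D\pmod u$. We have
$\rho(p^i)\le3$ for $p\nmid3rD$, and $\rho(p^i)\le3p^{i-\lceil(i-v_p(r))/3\rceil}$
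always. The Euler factors are thus at most $1+6/p+O(p^{-2})$ for $p\nmid3rD$, at most
$1+O(1/p)$ for $p\nmid r$, and $O(v_p(r)^2)$ for $p|r$. This gives (\ref{div}).

We now divide the terms of (\ref{dual}) into four classes. Consider first
$ml_1l_2D\ne0$. For given $D$ the weighted number of triples $(m,l_1,l_2)$ is bounded by
(\ref{div}), applied with $M'=2^iM$. By (\ref{arch}) and Lemma 5(ii) the contribution is
\[\ll P^{-3/2}\frac{HN}Z\cdot\frac{C(k)}{c^2}\,\frac{D_0}Z\cdot r^{1/3}M\cL^7
=P^{-3/2}cZ\,C(k)r^{1/3}\cL^7.\]
Summing over $Z$ and $k$ we obtain $O(r^{1/3}(P/T)^{3/2}\cL^9)$.

If $D=0$ and $m\ne0$ there are $O(\tau(|m|^3))$ choices for $\mathbf l$. Lemma 5(i) then
gives $O(P^{-3/2}NC(k)\cL^3)$, and the total is $O(r^{-1}(P/T)^{1/2}\cL^6)$.

If $m=0$ and $l_1l_2\ne0$, Lemma 5(iii) gives
\[\ll P^{-3/2}H_0Z^{-1}(c^*)^2\max_{\mathbf l}\prod_p|F_p(0,\mathbf l)|
\ll P^{-3/2}H_0Z^{-1}C(k).\]
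The total is $\ll P^{1/2}T^{\ep-5/6}\ll r^{-1}(rP/T)^{3/4}T^{\ep-1/12}$, since $r\ll P$.

Finally suppose that $l_1=0$, say. Undoing the Poisson summation in $h$ and $n_2$, and
integrating by parts in $n_1$, we bound these terms by
\[P^{-3/2}N\sum_k\sum_h(1+|h|/H_0)^{-2}\prod_{p|c}G_p(h),\]
where $G_p$ is the largest modulus of the $p$-part of the mean over $n_1$. The same
bound holds for the terms $l_1=l_2=0$. In the notation of \S4, $G_p=0$ if
$\lambda\ge2\max(1,\kappa)$. Let $p\nmid q$. For even $e$ we have $G_p\le p^{-1}$ if
$\lambda=1$, and $G_p\le1$ if $\lambda\le0$. For odd $e$ the corresponding bounds are
$p^{-1/2}$ and $0$. Thus $p^{2e/3}$ times the $h$-mean of $G_p$ vanishes for $e=1,3$, is
$O(p^{e/6-1})$ for $e=2,4,5$, and is $O(1)$ for $e\ge6$. For $p|q$ it is $p^{O(\kappa)}$.
By Rankin's trick the double sum is $O(P^{1/3}K^{1/6}T^\ep)$ for $h\ne0$, and it is
$O(K^{1/2})$ for $h=0$. The contribution is $O(r^{-1}T^{\ep-1/12})$. All four bounds are
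acceptable, and Lemma 4 is proved.

\section{A Mean-Value Estimate---Construction of a Majorant}
Fix a smooth $g\ge0$ supported in $(0,1)$, with integral $1$ and $g(1-t)=g(t)$, and put
$g_0(u)=\cL g(\cL u)$. If $L_E(s)=\sum a_nn^{-s}$ and $1/L_E(s)=\sum b_nn^{-s}$, we set
\[\fa(u)=\sum_n\frac{a_n}ng_0\Big(u-\frac{\log n}\cL\Big),\qquad
\fb(v)=\sum_n\frac{b_n}ng_0\Big(v-\frac{\log n}\cL\Big).\]
Thus $\fa*\fb=g_0*g_0$. A \emph{kernel} is a bounded real function $W(u,v)$ which
vanishes when $u$ or $v$ is large and positive. We write
\[S(W)=\iint\fa(u)\fb(v)W(u,v)\,du\,dv,\qquad
\hat W(\alpha,\beta)=\iint_{\mathbb R^2}We^{\alpha u+\beta v}\,du\,dv.\]
We say that $W$ has \emph{size $B$ at scale $c$} if $|W|\le B$ and
\[|\alpha(\alpha+\beta)\hat W(\alpha,\beta)|\le B(1+|\alpha-\beta|/c)^{-1}
\qquad(\Re\alpha=\Re\beta=c).\]
For such a kernel we define
\begin{equation}\label{norm}
\begin{split}
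V(u,v)&=\frac12\Big\{W(u,v)-\int_v^\infty\partial_uW(u,t)\,dt\Big\},\\
\|W\|^2&=V(0,0)^2+\int_0^\infty\!\!\int_0^\infty(\partial_uV-\partial_vV)^2\,du\,dv,
\end{split}
\end{equation}
with associated inner product $\langle\ ,\,\rangle$. By $\mathbf1$ we mean a smooth kernel
of small compact support which, for $u,v\ge0$, is a function of $u+v$ equal to $1$ near
$0$. Then $S(\mathbf1)=1$ and $\langle W,\mathbf1\rangle=V(0,0)$.

Fix a small $\delta>0$, and let $1\le y\le\cL^2$. We assume that, for $u,v\ge0$, the
kernel is supported in the union of the regions
\begin{equation}\label{reg}
{\rm I}:\ u+v\le\sigma_1,\qquad
{\rm II}:\ u+v\le\sigma_2,\quad2u+v\le\frac12+\frac{\log y}\cL,
\end{equation}
where $0\le\sigma_1\le\frac38-\delta$ and $\sigma_1+\sigma_2\le\frac34-2\delta$. Put
$\eta_0=(\log\cL)^2/\cL$ and $\Theta=(\log\cL)^{1/2}$. For a suitable constant
$C=C(\delta)$ let $\vartheta(E)=\prod(1-C/\Theta)$, the product being over the singular
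primes, and write $\E^*F=\E[1_\cG\vartheta F]$. By Lemmas 1 and 2 we have
$\Av\vartheta\to1$ and $\Av\vartheta^{-9}\ll1$.
\begin{lemma}
Let $W$ be supported as in (\ref{reg}), and have size $B$ at a scale $1\le c\le\cL^{2/3}$.

(i) If $\sigma_2\le\frac12-\eta_0$ then $\E^*S(W)^2\ll B^2$. If also $c=1$ then
$\E^*S(W)^2\le\|W\|^2+o(B^2)$, uniformly in $W$.

(ii) If $W$ vanishes for $u>2\eta_0$ then, for any $\sigma_2$,
\[\E^*S(W)^2\ll B^2+y^3\cL^{9+o(1)}\sup_{u,v\ge0}|W|^2.\]
\end{lemma}

Lemmas 3 and 4 concern expressions which are linear in $\gamma(n)$, so we must majorize
$S(W)^2$ by such an expression. For each prime $p\le T^2$ we treat
$\eta=p^{-\alpha/\cL}$ and $\xi=p^{-\beta/\cL}$ as formal variables, and take a second
pair $\eta',\xi'$. For a power series $x$ in $\xi,\eta$ we write $[x]=xx'$. We write
$K_p\succeq0$ if the coefficient matrix of a series in all four variables is positive
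semi-definite. Inequalities between such series may be multiplied over distinct primes.
A product $K=\prod K_p$ is a Dirichlet series, with coefficients $k(R,N,R',N')$ say, and
we put
\[K[F]=\sum k(R,N,R',N')F(R,N)\overline{F(R',N')}.\]
Let $R_p$ be the Euler factor of $L_E(1+\alpha/\cL)/L_E(1+\beta/\cL)$, with $R_p=1$ if
$p\ge5$ and the equation is not minimal at $p$. For $E\in\cC(T)$ we then have
$S(W)^2=(\prod[R_p])[W_g]$, where
\[W_g(R,N)=\iint W\Big(\frac{s+\log R}\cL,\frac{t+\log N}\cL\Big)g(s)g(t)\,ds\,dt.\]

Put $v_0=1$ and $v_j=(\xi-\eta)\xi^{j-1}$ for $j\ge1$. For $p\le3$ we set $\gamma_i=0$
when $i\ge1$. For $p\ge5$ we have
$R_p=(1+\gamma_1\xi+\chi\xi^2/p)/(1+\gamma_1\eta+\chi\eta^2/p)$, with
$\chi=1(p\nmid\Delta)$. Hence, for every $p$,
\begin{equation}\label{Rp}
R_p=1+\gamma_1v_1+\rho,\qquad\rho=\sum_{i=0}^1\sum_{k\ge0}\rho_{ik}v_1\xi^i\eta^k,
\qquad\rho_{ik}\ll\frac{k+1}{2^{k/2}p}.
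\end{equation}
If $p|\Delta$ the last bound holds with $p^2$ in place of $p$.

Let $J$ be an integer, large in terms of $\delta$. We define
\[\cD_p=\sum_{i,j\ge0}\gamma_{i+j}v_iv'_j,\qquad
\cN=\sum_{0\le i<J^2}\sum_{k\ge0}2^{-k/2}[v_1\xi^i\eta^k].\]
We put $S_p=0$ for $p\le3$, and otherwise
\begin{multline*}
S_p=\Theta\gamma_2\sum_{2\le j<J^2}[v_j]+\Theta\sum_{j\ge J^2}j^61(p^{[j/J]}|\Delta)[v_j]\\
+\Theta\sum_{t\ge1}\sum_{j\ge4t}j^6p^{2t}1(p^{4t}|a,\ p^{6t}|b)[v_j].
\end{multline*}
Finally, with a large constant $C_0$, let
\[K_p^+=\cD_p+S_p+\frac{C_0\Theta}p\cN,\qquad
K_p^0=\cD_p+S_p+\frac{v_2+v_2'+[v_1]}p+\frac\cN{p^2}.\]
We use $K_p^0$ only for $p>w$. In what follows we repeatedly apply the inequality
$\pm(xz'+x'z)\preceq\tau[x]+\tau^{-1}[z]$.

If $p$ is not singular, Lemma 1 shows that
\[\cD_p+S_p-[R_p]\succeq x+x'-O(\Theta/p)\cN,\qquad x=\gamma_2v_2-\rho.\]
Here $[x]\preceq O(p^{-2})\cN$ and $[1]\preceq2[R_p]+O(1/p)\cN$. Taking
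$\tau=1/(2\Theta p)$ we obtain
\begin{equation}\label{ns}
K_p^+\succeq(1-1/\Theta p)[R_p].
\end{equation}

Now let $p$ be singular, with $t$ as in Lemma 1, and put
$w_j=(j+1)^6p^{2\min(t,[j/4])}$. Consider a term with $i\le j$, $j\ge2$ and
$\gamma_{i+j}\ne0$. By Lemma 1 the coefficient of $[v_j]$ in $S_p$ is $\gg\Theta w_j$,
and similarly for $[v_i]$ if $i\ge2$. We have $[i/4]+[j/4]\ge[(i+j)/6]$ unless $i=j=3$,
so that
\[\gamma_{i+j}\ll(i+1)^{-3}j^{-2}(w_iw_j)^{1/2}.\]
The excluded term is diagonal, and has $\gamma_6\ge-\delta_5\ge-36$. We apply our
inequality to $w_i^{1/2}v_i$ and $w_j^{1/2}v_j$, taking $\tau=1$ if $i\ge2$, and taking
$\tau$ to be a large multiple of $1/\Theta$ if $i\le1$. Since $\gamma_2\ge4/5$ and
$|\gamma_1|\le1/5$ this yields
\[\cD_p+S_p\succeq(1-O(1/\Theta))[1+\gamma_1v_1]+\tfrac12[v_1]+\tfrac12\Theta[v_2].\]
In view of (\ref{Rp}) it follows that, for singular $p$,
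\begin{equation}\label{sing}
K_p^+,\,K_p^0\succeq(1-C/\Theta)[R_p],\qquad K_p^0\preceq(1+C/\Theta p)K_p^+.
\end{equation}

We now put $K^+=\prod K_p^+$ and $K=\prod_{p\le w}K_p^+\prod_{p>w}K_p^0$. Let $K^*$ be
obtained from $K$ by using $[R_p]$ at the non-singular primes $p>w$. For $\Delta\ne0$,
(\ref{ns}) and (\ref{sing}) give
\begin{equation}\label{sand}
(1-o(1))\,\vartheta\prod_p[R_p]\preceq K^*\preceq\cL K^+.
\end{equation}

\section{Lemma 6---Completion of the Proof}
Let $\bar K$ denote the mean of $K$ over $(a,b)\in\prod\mathbb Z_p^2$. Suppose that
$F(R,N)$ is supported in the regions (\ref{reg}), up to bounded factors in $R=T^u$ and
$N=T^v$, and in $R\le R_0$. Suppose also that $F$ and sufficiently many of its derivatives
with respect to $\log N$ are $O(1)$. We may assume that $T^{\sigma_2}\le yT^{1/2}$. We
claim that, for some constant $c_0>0$,
\begin{equation}\label{mean}
\E K[F]-\bar K[F]\ll y^{8/3}T^{(2\sigma_2-1)/6}\cL^{9+o(1)}(\log2R_0)^{O(1)}+T^{-c_0},
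\end{equation}
and that the same holds for $K^+$.

We expand the product by choosing, at each prime, either $\cD_p$ or one of the other
monomials. Such a monomial has total degree $2j\ge2$, and its coefficient is of one of
four types. Type (a) is independent of $(a,b)$, and types (b), (c), (d) come from the three
sums in $S_p$. Let $Q=\prod p^{2j}$ over all the chosen monomials. Let $e=\prod p$ over type
(b), $q=72\prod p^{[j/J]}$ over type (c), and $d=\prod p^t$ over type (d). Since
$\sum v_jx^j=(1-\eta x)/(1-\xi x)$, the factors $\cD_p$ and $\gamma_2$ combine to give a
sum of
\[\mu(r_1)\mu(r_2)\gamma(e^2r_1r_2n_1n_2),\qquad(r_1r_2n_1n_2,6Q)=1,\]
with a weight which is smooth in $n_1$ and $n_2$.

By Lemma 1 and Rankin's trick, the moduli of all the terms sum to $O(T^{1/2+\ep})$,
uniformly in $(a,b)$. We may therefore discard any set of pairs of total weight
$O(T^{-3/5})$. This applies to the irregular pairs, and also shows that terms with
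$d>T^{1/15}$ are negligible in both $\E K$ and $\bar K$. For smaller $d$ we replace $(a,b)$
by $(d^4a,d^6b)$. This produces a factor $d^{-10}$, and replaces $T$ by
$T'=Td^{-12}\ge T^{1/5}$. The terms with $er_1r_2n_1n_2=1$ then give $\bar K[F]$, because
$\gamma(n)$ has mean zero for $n>1$.

For the other terms we split $F$ smoothly between regions I and II. If at least one factor
$F$ is in region I, we fix the monomials of types (c) and (d). The coefficient of
$\gamma(n)$ is then $O(T^\ep)$, and Lemma 3 applies with $\Pi\ll dT^{-2\delta}$, since
$Q\ge e^4d^8$. We save a power of $T$, while a prime of type (c) or (d) contributes a
factor $\Theta j^6p^{O(j/J)}$ or $O(\Theta j^6p^{-6t})$. On inserting $(T^2/Q)^\ep\ge1$, we
see that these factors sum to $O(T^{3\ep})$ if $J$ is large.

If both factors are in region II we remove the coprimality conditions on $n_1,n_2$ at
primes not dividing $q$ by M\"obius inversion. We then apply Lemma 4 with
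$r=e^2r_1r_2f$, where $f=\prod p^i$ with $i\le2$. By (\ref{reg}),
\[\frac{rP}{T'}\ll\frac{y^2e^4fd^{12}}Q,\qquad
\frac P{T'}\ll T^{2\sigma_2-1}\frac{e^2d^{12}}Q.\]
In the first term of Lemma 4 the dyadic sums over $N_1$ and $N_2$ are geometric, and the
sum over $r_1,r_2$ gives $(\log2R_0)^{O(1)}$. Primes of the four types contribute factors
which are $O(\Theta)$ times
\[p^{-1-j/3},\qquad p^{-4/3},\qquad j^6p^{O(j/J)-j/3},\qquad j^6p^{(2-2t-j)/3}.\]
These sum to $O(\Theta p^{-4/3})$, so the product over $p$ is $\cL^{o(1)}$. In the second
term we save $T^{1/65}$, and the factors are $p^{-1}$, $p^{-4/3}$, $j^6p^{O(j/J)}$ and
$j^6p^{(2-8t)/3}$. We sum these by inserting $(T^2/Q)^\ep$ as before. This proves
(\ref{mean}).

Next we compare $K$ with $K^*$ for regular pairs. If $p>w$ is not singular, and the
variables have modulus at most $1$, then
\[\frac{K_p^0}{[R_p]}=1+\frac{1-a_p^2/p}p\,([v_1]-\eta v_1-\eta'v_1')
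+O\Big(p^{-3/2}+\frac\Theta p1(p|\Delta)\Big).\]
By (\ref{sym}) and partial summation, the Dirichlet series $K/K^*$ is therefore
\[1+O((1+z)\cL^{O(1)}\exp\{-(\log\cL)^2\})\]
for purely imaginary arguments. Here and below
$z=\max(|\alpha|,|\beta|,|\alpha'|,|\beta'|)$.

For $R,N\ge1$ we may write $W_g=\int\Omega(\mathbf t)R^{-it_1}N^{-it_2}d\mathbf t$, where
$\int|\Omega|(1+|\mathbf t|)^Ad\mathbf t\ll_AB\cL^2$. Let $\chi_{\mathbf t}$ be
$R^{-it_1}N^{-it_2}$ times a smooth cut-off, equal to $1$ on the regions (\ref{reg}) and
supported within bounded factors of them. These regions are closed under taking divisors,
so Cauchy's inequality for the positive form $K^*$ gives
\[K[W_g]-K^*[W_g]\ll B\cL^{O(1)}e^{-(\log\cL)^2}
\int|\Omega(\mathbf t)|(1+|\mathbf t|)K^*[\chi_{\mathbf t}]\,d\mathbf t.\]
We use (\ref{sand}), then (\ref{mean}) for $K^+$, and the trivial bound
$\bar K^+[\chi_{\mathbf t}]\ll\cL^{O(\Theta)}$. The mean of the right-hand side over
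regular pairs is thus $o(B^2)$. Hence $\E^*S(W)^2$ is at most $(1+o(1))\bar K[W_g]$,
together with errors which, by (\ref{mean}), are acceptable in both parts of Lemma 6.

It remains to evaluate $\bar K[W_g]$, for which we may extend the product to all primes.
With $\hat g(s)=\int g(t)e^{-st}dt$ we have
\[\bar K[W_g]=\frac1{(2\pi i)^4}\int\hat W(\alpha,\beta)\hat W(\alpha',\beta')\,\bar K
\prod_{s=\alpha,\beta,\alpha',\beta'}\hat g(s/\cL)\,ds,\]
the integrals being on the lines $\Re s=c$. The mean of $\cD_p$ is $1$, and that of $S_p$ is
$O(\Theta p^{-2}|v_1v_1'|)$. Writing $Z(s)=\zeta(1+s/\cL)$ we deduce that
\[\bar K=\frac{Z(2\beta)Z(2\beta')Z(\alpha+\alpha')Z(\beta+\beta')}
{Z(\alpha+\beta)Z(\alpha'+\beta')Z(\alpha+\beta')Z(\alpha'+\beta)}\,K_1,\]
where
\[K_1=\prod_{p\le w}\Big(1+O\Big(\frac\Theta p\min\Big(1,\frac{z\log p}\cL\Big)\Big)\Big)
\prod_{p>w}(1+O(\Theta p^{-2})).\]
Thus $K_1=1+o(1)$ for $z\le\cL^{9/10}$, and $K_1\ll\cL^{o(1)}$ always. It follows that
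$\bar K$ tends pointwise to
\[K_\infty=\frac{\alpha+\beta}{2\beta}\,\frac{\alpha'+\beta'}{2\beta'}
\Big\{1+\frac{(\alpha-\beta)(\alpha'-\beta')}{(\alpha+\alpha')(\beta+\beta')}\Big\},\]
and that $\bar K\ll|K_\infty|(z/c)^{1/10}(1+z/\cL)^{O(1)}$. (The quotient of zeta-functions
is the diagonal term in the orthogonal ratios conjecture \cite{CFZ}.) Our hypothesis on
$\hat W$ now shows that the integral is $O(B^2)$. For $c=1$, dominated convergence allows us
to replace $\bar K\prod\hat g$ by $K_\infty$, with error $o(B^2)$. Since
$\hat V=(\alpha+\beta)\hat W/2\beta$, the result is $\|W\|^2$. This proves Lemma 6.

We shall also use the last calculation for a random Euler product with
$a_p=\pm\sqrt p$, the signs being independent and uniform. The expectation of $[R_p]$ is then
$1+(v_2+v_2'+[v_1])/p+O(p^{-3/2}(|v_1|+|v_1'|))$. Hence in this model
\begin{equation}\label{model}
\mbox{the expectation of }S(W)S(W')\mbox{ is }\langle W,W'\rangle+o(1)
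\end{equation}
for kernels of bounded size at scale $1$, whatever their support.

\section{Theorem 3---The Hyperbola Method}
Let $8\le j\le\cL^{2/3}$, and let $\mathcal B_j$ be the set of $E\in\cG$ with $r(E)>j$ and
$r(E)\equiv j\pmod2$. For such a curve the function
\[(\sqrt{N_E}/2\pi)^s\Gamma(1+s)L_E(1+s)\{e^{s/2}\hat g(s)\}^3s^{-j-1}\]
is entire and odd, so its integral along $\Re s=2$ vanishes. On inserting Euler's integral
for $\Gamma(1+s)$, and noting that $\fa*g_0*g_0=\fa*\fa*\fb$, we obtain
\begin{equation}\label{van}
\int(\fa*\fa*\fb)(u)f_E(u)\,du=0,\qquad
f_E(u)=\frac{\int_0^\infty(U_y-u)_+^je^{-y}dy}{\int_0^\infty(U_y)_+^je^{-y}dy}.
\end{equation}
Here $U_y=\{\log(y\sqrt{N_E}/2\pi)+\frac32\}/\cL$, so that $U_1=\frac12+O(\cL^{-3/4})$ and
$U_1\le\frac12+O(1/\cL)$. Put $\varpi(u)=\exp(-c_1T^{u-1/2})$ with a small constant $c_1$.
Separating the range $|\log y|\le\cL^{1/4}$, we find that for $u\ge0$ and $i\le7$
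\begin{equation}\label{fE}
f_E^{(i)}(u)=(-2j)^ie^{-2ju}+O(j^{i-1}e^{-ju}),\qquad f_E^{(i)}(u)\ll j^ie^{-ju}\varpi(u).
\end{equation}
For fixed $j$ these derivatives tend uniformly to those of $f(u)=(1-2u)_+^j$.

Given $\kappa>0$ let $\phi_k(x)=\kappa^kx^{k-1}e^{-\kappa x}/(k-1)!$ for $x>0$, and
$\phi_k(x)=0$ otherwise. Then $\phi_k*\phi_l=\phi_{k+l}$, and
\begin{equation}\label{rep}
F(u)=\int\phi_k(U-u)\,(1-\kappa^{-1}\partial)^kF(U)\,dU
\end{equation}
for $F\in C^k$ decaying at $+\infty$. We put $A=\fa*\phi_3$, $B=\fb*\phi_1$, $H=A*A*B$ and
\[\Psi(s,x)=\int_s^xA(t)B(x-t)\,dt.\]
By the symmetry between the two factors $A$ we have
\begin{equation}\label{hyp}
H(U)=2\int_0^{U/2}A(s)\Psi(s,U-s)\,ds.
\end{equation}

Our mollifier is $M=\int\fb(v)m(v)dv$. Here $m$ vanishes for $v\ge\ell=\frac18-2\delta$ and
is constant for $v\le0$. We assume that $m$ is Lipschitz, and that $m'$ has total variation
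$O(B_0)$. Define
\[X_s=\phi_3(s-u)m(v),\qquad
Y_{s,x}=\phi_4(x)\mathbf1-\int_0^s\phi_3(t-u)\phi_1(x-t-v)\,dt.\]
For fixed $\kappa$ we have $A*B=\phi_4+o(1)$, whence $A(s)M=S(X_s)$ and
$\Psi(s,x)=S(Y_{s,x})+o(1)$. The transforms of these kernels are
$O(B_0|\alpha|^{-3}|\beta|^{-2})$ and $O(|\alpha|^{-3}|\beta|^{-1}(1+|\alpha-\beta|)^{-1})$,
so they have sizes $O(B_0)$ and $O(1)$ at scale $1$. The point of (\ref{hyp}) is that the
integral in $Y_{s,U-s}$ is supported on
\[u\le s,\qquad u+v\le U-s,\qquad2u+v\le U,\]
which is a region of type II.
\begin{lemma}
For fixed $\kappa$ we have $\E^*|MH(U)|\ll B_0$ when $U\le\frac12-\eta_0$, and
\[\E^*\int_{1/2-\eta_0}^\infty|MH(U)|\varpi(U)\,dU=o(B_0).\]
\end{lemma}
Let $y=\max(1,T^{U-1/2})$. If $y>\cL^2$ the trivial bound $MH(U)\ll B_0T^{O(U)}$ suffices.
Otherwise we use (\ref{hyp}) and Cauchy's inequality. Lemma 6(i) applies to every $X_s$, and
applies to $Y_{s,U-s}$ unless $U>\frac12-\eta_0$ and $s\le2\eta_0$. In that case the integral
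in $Y_{s,U-s}$ is $O(\eta_0^3)$ for $u,v\ge0$, so Lemma 6(ii) gives
$\E^*\Psi^2\ll y^3\cL^{3+o(1)}$. These pairs $(s,U)$ have measure $O(\eta_0^2)$, and
contribute $O(B_0\cL^{-1/2+o(1)})$. The lemma follows.

We can now prove the first assertion of Theorem 3. Let $\chi$ be smooth, equal to $1$ for
$u\le1/20$ and to $0$ for $u\ge1/10$, and take $m(v)=e^{-2jv}\chi(v)$ for $v\ge0$. We multiply
(\ref{van}) by $M$, and write $f_E=f_E\chi+f_E(1-\chi)$. By (\ref{fE}), (\ref{rep}) and Lemma 7
with $\kappa=1$, the modulus of the second part has $\E^*$-mean $O(j^8e^{-j/20})$.

The first part is $S(F_E(u)m(v))$, where $F_E$ is $f_E\chi$ averaged against $g_0*g_0$. We
subtract from this kernel the function $\hat g(2j/\cL)^2e^{-2j(u+v)}\chi(u+v)$, on which $S$
takes the value $1+o(1)$. By (\ref{fE}) the difference $W_E$ satisfies
\[\partial_u^i\partial_v^{i'}W_E\ll j^{i+i'-1}e^{-j(u+v)}\qquad(i,i'\le3).\]
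We apply (\ref{rep}) in both variables with $\kappa=4j$, and obtain
\[S(W_E)\ll j^{-1}\int_0^{1/10}\!\!\int_0^{1/10}e^{-j(s+t)}
|S(\phi_3(s-u)\phi_3(t-v))|\,ds\,dt.\]
The kernel on the right is independent of $E$, and has size $O(j^2e^{j(s+t)/2})$ at scale
$j/2$. Hence $\E^*S(W_E)^2\ll j^{-2}$, by Lemma 6(i). We conclude that
$\E^*1_{\mathcal B_j}\ll j^{-2}$ for $8\le j\le\cL^{2/3}$. Since $r(E)\ll\cL$ this gives
$\E^*r(E)^{5/4}\ll1$. H\"older's inequality, together with $\Av\vartheta^{-9}\ll1$, then yields
$\Av r(E)^{9/8}\ll1$.

\section{Theorem 3---The Numerical Bounds}
We now fix $j\ge8$, and take $\kappa=4j$, $\theta=\frac14$, $\sigma=\frac38-\delta$ and
$q=(1-\kappa^{-1}\partial)^7f\ge0$. For $U>\sigma$ we use (\ref{hyp}), while for $U\le\sigma$ we
use
\[H(U)=\int_0^\theta A(s)(A*B)(U-s)\,ds+\int_0^{(U-\theta)_+}A(s)\Psi(\theta,U-s)\,ds.\]
Put $q_1(s)=\int_0^\sigma q(U)\phi_4(U-s)dU$. For $u\ge0$ we have $f=f_1+f_2$, where
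\begin{align*}
f_1(u)&=\int_0^\theta q_1(s)\phi_3(s-u)\,ds,\\
f_2(u)&=\int_\theta^\sigma q_1(s)\phi_3(s-u)\,ds+\int_\sigma^{1/2}q(U)\phi_7(U-u)\,dU.
\end{align*}
We write $f_1m$ for the kernel $f_1(u)m(v)$, and so on. By (\ref{van}) and Lemma 7 we have
$\E^*[1_{\mathcal B_j}|S(f_1m)+\mathcal T|]=o(1)$, where
\begin{multline*}
\mathcal T=\int_\theta^\sigma q(U)\int_0^{U-\theta}S(X_s)S(Y_{\theta,U-s})\,ds\,dU\\
+2\int_\sigma^{1/2-\eta_0}q(U)\int_0^{U/2}S(X_s)S(Y_{s,U-s})\,ds\,dU.
\end{multline*}

We now use $-S(X)S(Y)\le\frac14S(\lambda X-\lambda^{-1}Y)^2$. Lemma 6(i) applies to this kernel.
In the first integral it is supported in region I, and in the second we take $\sigma_1=s+\ell$
and $\sigma_2=U-s$. The mean is thus at most
\[\tfrac14\lambda^2\|X\|^2+\tfrac14\lambda^{-2}\|Y\|^2-\tfrac12\langle X,Y\rangle+o(1).\]
Our convolution identities hold equally for the random Euler product. It follows from
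(\ref{model}) that the terms $\langle X,Y\rangle$ integrate to
$\langle f_2m,\mathbf1\rangle+o(1)$.

All the norms are continuous in $\delta$, so we may compute them with $\delta=0$. They are
unchanged if we multiply the variables by $2j$, and after this we have
\[f(u)=(1-u/j)_+^j,\qquad\kappa=2,\qquad\ell=j/4,\qquad\theta=j/2,\qquad\sigma=3j/4.\]
The function $\phi=\phi_3=4x^2e^{-2x}$ has $\int\phi^2=\frac38$, $\int\phi'^2=\frac12$ and
$\int\phi''^2=6$. We choose $m=-n'$ on $[0,\ell]$, where
\[n(v)=\epsilon\{e^{2\ell-v}-(1+2\ell-2v)e^v\},\qquad\epsilon=(e^{2\ell}-1)^{-1}.\]
Then $n(\ell)=m(\ell)=0$, $n''=n+4\epsilon e^v$, $n(0)=1-2\ell\epsilon$ and
$m(0)=1+2\ell\epsilon$. Moreover
\[I_0=\int_0^\ell n^2\le\tfrac12n(0)^2,\qquad I_1=\int_0^\ell ne^v=\ell-1+2\ell\epsilon.\]

For a kernel $F(u)m(v)$ we have $V=\frac12(Fm-F'n)$ and
$(\partial_u-\partial_v)V=\frac12(Fn''-F''n)$. Hence $\langle fm,\mathbf1\rangle=1$, and
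$V_0=\|fm-\mathbf1\|^2$ is given by
\[V_0=\frac{(4j^2-4j-1)I_0}{4j(2j-3)(4j^2-1)}+\frac{2\epsilon I_1}{4j^2-1}
+\frac{2\epsilon j}{2j+1}\le\frac1{16j(j-1)}+\epsilon.\]
Similarly $\|X_s\|^2\le\nu+x_s^2$, where
\[\nu=\tfrac14(\tfrac{59}8I_0+7\epsilon I_1+3\epsilon)\le\tfrac{59}{64},\qquad
x_s=\tfrac12\{\phi(s)m(0)+\phi'(s)n(0)\}.\]
Since $x_s$ is a convex combination of $\phi$ and $\frac12(\phi+\phi')$ we have
$x_s^2\le\frac13$. We also have $\int_0^\infty x_s^2ds\le\frac7{32}$.

For $u,v\ge0$ the kernel $Y_{s,x}$ differs from $\int_s^x\phi(t-u)\phi_1(x-t-v)dt$ by a function
of $u+v$ which vanishes at the origin, so the two have the same norm. Put $L=x-s$ and
$\phi_*(t)=\int_0^t\phi_1$. For the latter kernel we find that
\begin{align*}
(\partial_u-\partial_v)V&=\tfrac12\{\phi(s-u)\phi_1(L-v)+\phi'(s-u)\phi_*(L-v)\},\\
V(0,0)&=\int_s^x\phi(t)\phi_1(x-t)\,dt-\tfrac12\phi(s)\phi_*(L).
\end{align*}
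The square of the first expression integrates to at most $\frac18\{L+e^{-2L}-e^{-4L}+\phi(s)^2\}$.
If $s\ge1$ then $|V(0,0)|\le\frac12\phi(s)$, as $\phi$ is decreasing there. If $s<1$ then $x\ge5$
in our application, and the integral is at most $\phi_4(5)<0.0152$. Thus
\[\|Y_{s,x}\|^2\le\tfrac18(x-s)+0.0315+\tfrac38\phi(s)^2.\]
For $s=\theta\ge4$ the last two terms total less than $0.032$.

Define
\[A_1=\int_\theta^\sigma(U-\theta)q,\quad A_2=\int_\theta^\sigma(U-\theta)^2q,\quad
A_3=\int_\sigma^jq,\quad A_4=\int_\sigma^jU^2q.\]
In the first part of $\mathcal T$ we choose the best constant $\lambda$. The terms $\|X\|^2$ and
$\|Y\|^2$ then contribute at most $\frac12\rho_1$, where
\[\rho_1=\{(\nu+\tfrac13)A_1(\tfrac1{16}A_2+0.032A_1)\}^{1/2}.\]
In the second part $U\ge6$, so that
\[2\int_0^{U/2}\|X_s\|^2ds\le(\nu+0.08)U,\qquad
2\int_0^{U/2}\|Y_{s,U-s}\|^2ds\le0.076U^2.\]
Choosing $\lambda$ as a function of $U$ we get at most $\frac12\rho_2$, where
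\[\rho_2=0.276(\nu+0.08)^{1/2}\sigma^{-1/2}A_4.\]

Since $q_1\le(1-\frac12\partial)^3f$, the total weight of the translates making up $f_2$ is at most
$\mu_0=2^{2-j}+A_3$. We have $\phi_3(4),\phi_7(6)<0.051$, and $-2\phi_k\le\phi_k'\le0$ beyond these
points. Each translate therefore gives a kernel with $|V(0,0)|\le0.03$, and with norm at most
$(\nu+0.001)^{1/2}<1$. Hence $|\langle f_2m,\mathbf1\rangle|\le0.03\mu_0$ and
$\|f_1m-\mathbf1\|\le\tau_0$, where $\tau_0=V_0^{1/2}+\mu_0$.

Put $\rho_0=\frac12(\rho_1+\rho_2+0.03\mu_0)$ and $\pi^*=\limsup\E^*1_{\mathcal B_j}$. We average the
inequality $1\le S(f_1m)+|S(f_1m-\mathbf1)|$ over $\mathcal B_j$, and obtain
$\pi^*\le\rho_0+\tau_0\sqrt{\pi^*}$. Since $\Av\vartheta\to1$, it follows from (\ref{av}) that
\begin{equation}\label{fin}
\frac{\pi_j}{1.002}\le\frac14\Big(\tau_0+\sqrt{\tau_0^2+4\rho_0}\Big)^2\le\tau_0^2+2\rho_0.
\end{equation}
The $A_i$ are computed from the polynomial
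\[q(U)=\frac{j!}{j^j}\sum_{i=0}^7\binom7i\frac{(j-U)^{j-i}}{2^i(j-i)!},\]
and we obtain the following upper bounds.
\[\begin{array}{c|ccccccc}
j&I_0&\nu&V_0&A_1&A_2&A_3&A_4\\\hline
8&0.3224&0.644&0.0185&0.0981&0.0916&0.00416&0.168\\
10&0.3999&0.761&0.0071&0.0269&0.0268&0.00030&0.0183
\end{array}\]
For $j=8$ these give $\rho_0\le0.023$ and $\tau_0\le0.156$, and for $j=10$ they give
$\rho_0\le0.0053$ and $\tau_0\le0.089$. Thus $\pi_8\le0.062$ and $\pi_{10}\le0.017$, by (\ref{fin}).

For $j\ge12$ termwise integration shows that $A_1,A_2\le2^{5-j}$, $A_3\le3^74^{-j-1}$ and
$A_4\le j^2A_3$. Hence $2\rho_0\le13\cdot2^{-j}$ and $\tau_0^2\le V_0+2^{-j}$. In view of (\ref{fin})
and our bound for $V_0$, the proof of Theorem 3 is complete.

\section{Deduction of Theorems 1 and 2}
We combine (A), (B) and (C) by linear inequalities, in the manner of \cite{BS} and \cite{BSZ}.
Write $r=r(E)$ and $s=s(E)$, and let $\iota=1$ if $r$ is odd and $\iota=0$ otherwise. By (A) we have
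$\Av5^s\le6+o(1)$ and $0.275\le\Av\iota\le0.725$ for large $T$.

Let $\mathcal J$ consist of the even integers $j\ge8$ and the odd integers $j\ge41$. We claim that
\[r\le\tfrac13(5^s-1-\iota)+2\,\#\{j\in\mathcal J:\ j<r,\ j\equiv r\ ({\rm mod}\ 2)\}.\]
For $s\le1$ this follows from (C). For $s\ge2$ the first term is, by (B), at least $8$ if $r$ is even
and at least $41$ if $r$ is odd. The moment bound in Theorem 3 allows us to sum the upper densities
over $j$, whence
\[\limsup\Av r\le\frac{5-0.275}3+2\sum_{j\in\mathcal J}\pi_j
\le1.575+2(0.062+0.017+0.0123)<1.76.\]
This proves Theorem 1.

For Theorem 2 we take the second moment of the explicit formula. Moments were used in this way in
\cite[\S7]{HB} and \cite{CJ}, and Lemma 3 allows a longer sum. Let $x=T^{3/8-\delta}$. Under the
Riemann Hypothesis, \cite[(2.1)]{HB} and (\ref{sym}) show that every regular $E\in\cC(T)$ has
$r\le Z$, where
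\[Z=\frac{\log T}{\log x}+\frac12+o(1)+Z_1,\qquad
Z_1=\frac2{\log x}\sum_{5\le p\le x}\gamma(p)(\log p)\Big(1-\frac{\log p}{\log x}\Big).\]
Lemma 3 shows that $\E Z_1=o(1)$, and that the terms $\gamma(pp')$ with $p\ne p'$ contribute $o(1)$ to
$\E Z_1^2$. By Lemma 2 the diagonal terms give $4\int_0^1u(1-u)^2du+o(1)=\frac13+o(1)$. Hence
$\E(Z-3)^2=\frac{13}{36}+O(\delta)+o(1)$.

We now have
\[r\le\tfrac5{32}(5^s-1)+\tfrac38\iota+\tfrac14(Z-3)^2.\]
Indeed this follows from (C) if $s\le1$, and is otherwise trivial if $r\le3$. If $r\ge4$ then
$(Z-3)^2\ge(r-3)^2$. For even $r$ we use $r\le\frac{15}4+\frac14(r-3)^2$, which is equivalent to
$(r-4)(r-6)\ge0$. For odd $r$ we have $s\ge3$, and we use $r\le4+\frac14(r-3)^2$. On averaging and
letting $\delta\to0$ we conclude that
\[\limsup\Av r\le\frac{25}{32}+\frac38\times0.725+1.002\times\frac{13}{144}<1.144,\]
which proves Theorem 2.

\end{document}
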